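\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{esint}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\en}[1]{\left\langle #1 \right\rangle}
\newcommand{\Ah}{A_{\mathrm{hom}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfq}{\mathsf{q}}
\newcommand{\sfg}{\mathsf{g}}
\newcommand{\sfr}{\mathsf{r}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title{Green's function for random elliptic equations:\\ Carleman estimates and large-scale analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
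\maketitle

\begin{abstract}
We consider the operator $-\nabla\cdot A\nabla$ in $\R^d$, $d\ge3$, for a stationary and uniformly elliptic coefficient field with finite range of dependence, arbitrary contrast, and no smoothness. We prove that it satisfies the Carleman estimate of the Laplacian with weight $|x|^\nu$, up to a subexponential factor, outside a ball of radius $|\nu|\log^K|\nu|$. The estimate holds for all orders at once, above a random minimal radius with finite moments. It follows that solutions are analytic on large scales: on a ball of radius $R$, their expansion in corrected polynomials and the multipole expansion of the Green's function converge geometrically up to order $R/\log^KR$. Doubling and three-ball inequalities hold up to the same frequency. Apart from the logarithm, this is the optimal range known for periodic coefficients. The proof constructs a Green's function for the conjugated operator by a renormalized expansion, which is controlled by the square sum of its kernel and not by its operator norm.
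\end{abstract}

\section{Introduction}

One of the main findings of quantitative stochastic homogenization is that an operator $L=-\nabla\cdot A\nabla$ with random coefficients is far more regular on large scales than uniform ellipticity alone would guarantee. The idea goes back to Avellaneda and Lin \cite{AL} in the periodic case. For random coefficients, Armstrong and Smart \cite{AS} and Gloria, Neukamm, and Otto \cite{GNO} proved a Lipschitz estimate for $A$-harmonic functions (solutions of $Lu=0$) above a random minimal radius. Bella and Giunti \cite{BG} converted this estimate into moment bounds for the Green's function and its first and mixed second derivatives.

The theory has been pushed to every fixed order. Write $M(u,r):=(\fint_{B_r}u^2)^{1/2}$, and let $\cA_m$ be the space of $A$-harmonic functions on $\R^d$ with $M(u,r)=o(r^{m+1})$ as $r\to\infty$. By results of Fischer and Otto \cite{FO} and of Armstrong, Kuusi, and Mourrat \cite[Theorem 3.8]{AKM}, $\cA_m$ has the dimension of the space of harmonic polynomials of degree at most $m$. Moreover, above a minimal radius, every $A$-harmonic function in $B_R$ satisfies
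\begin{equation}\label{fixed}
 \inf_{p\in\cA_m}M(u-p,r)\le C(m)\Big(\frac rR\Big)^{m+\frac12}M(u,R).
\end{equation}
The dual statement, a multipole expansion in exterior domains, was developed by Bella, Giunti, and Otto \cite{BGO}. In all these results the order $m$ is fixed.

Harmonic functions are more than smooth. They satisfy \eqref{fixed} with $C(m)=C^{m+1}$, and they obey doubling and three-ball inequalities. For rough coefficients in $d\ge3$ unique continuation fails, by the examples of Pli\'s \cite{Plis}, Miller \cite{Miller}, and Filonov \cite{Filonov}. One may thus ask how much analyticity homogenization restores. For periodic coefficients, quantitative unique continuation was studied in \cite{LS,KZZ}, and the optimal range was found by Armstrong, Kuusi, and Smart \cite{AKS1,AKS2}: at scale $r$, analyticity and unique continuation hold up to order $m\sim r$, and not beyond. Their proof rests on periodic correctors of all orders. In a random medium only the correctors of order less than $d/2$ can in general be chosen stationary (see the discussion in \cite{DLP}), and to our knowledge no counterpart of these theorems was available.

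In the present paper we show that the periodic results hold in random media up to order $m\sim r/\log^Kr$. They all follow from one Carleman estimate, Theorem \ref{thm1}.

Let us explain why this is not a matter of convergence rates. At distance $r$ from the origin, a solution of order $m$ varies on the scale $r/m$. On that scale $L$ differs from the homogenized operator by a power of $m/r$. On the other hand, the Carleman estimate for the Laplacian only tolerates relative perturbations of size $m^{-1/2}$, even with a convexified weight. A direct comparison of the two operators therefore stops when $m$ reaches some power $r^\gamma$ with $\gamma<1$. When $m=r/\log^Kr$ the perturbation is only logarithmically small, and it exceeds the tolerance by a power of $r$.

The mechanism we use is the following. After conjugation with an exponential weight, the symbol of the Laplacian is $(\xi+i\theta)\cdot(\xi+i\theta)$, which vanishes on a sphere of codimension \emph{two}. Hence the Green's function of the conjugated operator, although large as an operator, has a kernel that is square summable up to a logarithm. Once the self-energy is subtracted, it is this square sum that governs the expansion in a weakly dependent random perturbation. The self-energy has a small first moment, and so it does not destroy the pseudoconvexity of the weight. By contrast, for $-\Delta-E$ with $E>0$ the symbol vanishes on a hypersurface and the square sum diverges like a power, which is why the Born series breaks down at the mean free path (see \cite{BDH}).

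Several of our tools are borrowed. The conjugated Green's function is that of Faddeev, used by Sylvester and Uhlmann \cite{SU}, and the commutator argument is H\"ormander's \cite{H}. Our coarse-graining is the block spin transformation of Gaw\k{e}dzki and Kupiainen \cite{GK}. Self-energy renormalization is standard for random Schr\"odinger operators \cite{ESY,Elgart}, and expansions in irreducible paths were brought into homogenization by Bourgain \cite{Bourgain}; see also \cite{DLP}. The connected partitions below are those of Lehner \cite{Lehner}. Graphs with two disjoint spanning subgraphs play a similar role in the work of Yang, Yau, and Yin \cite{YYY} on band matrices.

The next section contains the assumptions, Theorem \ref{thm1}, and its four corollaries. We prove the theorem in Section \ref{sec:thm} and the corollaries in Section \ref{sec:cor}.

\medskip
{\bf Notation.} Constants $C$ depend only on the dimension $d$ and the ellipticity constant $\lambda$, and may change from line to line. We write $\en{\cdot}$ for the expectation and $B_r$ for the ball of radius $r$ about the origin. The symbol $\|\cdot\|$ denotes the norm of $L^2$ or $\ell^2$, or the corresponding operator norm, and $\|u\|_\nu:=\||x|^\nu u\|$.

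\section{The main result}

Let $A$ be a random measurable field of symmetric matrices on $\R^d$ with $\lambda\le A\le\lambda^{-1}$. We assume that its law is invariant under translations by $\Z^d$, and that its restrictions to sets at distance at least $1$ are independent.

After a linear change of variables of determinant one and multiplication of $A$ by a constant, we may assume that the homogenized matrix is $\Ah=\mathrm{Id}$. This changes $\lambda$ and the range of dependence by bounded factors, and replaces $\Z^d$ by a lattice $\Gamma$ with a fundamental parallelepiped $\square$ of volume one. In the original variables our balls are the ellipsoids of $\Ah$.

The only input from homogenization theory in the proof of Theorem \ref{thm1} is a weak form of the corrector estimates of \cite{GO} and \cite[Chapters 4 and 6]{AKM}. There are correctors $\phi_i$ and skew-symmetric flux correctors $\sigma_i$, both in $H^1_{\rm loc}$, such that $A(e_i+\nabla\phi_i)=e_i+\nabla\cdot\sigma_i$ and
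\begin{equation}\label{corr}
 \Big\langle\Big(\int_{B_1(x)}|(\phi,\sigma)|^2\Big)^{\frac q2}\Big\rangle^{\frac1q}\le Cq^C(1+|x|)^{\frac12}
 \qquad\text{for all }x\in\R^d,\ q\ge2 .
\end{equation}

\begin{theorem}\label{thm1}
Let $d\ge3$. There exist an exponent $K=K(d,\lambda)$ and a random radius $r_\sharp$ with
\begin{equation}\label{tail}
 \Prob[r_\sharp>t]\le C\exp(-\log^3t)\qquad\text{for }t\ge2,
\end{equation}
such that almost surely the following holds. Let $\nu+\frac{d+1}2\in\Z$, and set
\[
 \tau:=2+|\nu|,\qquad \sfr(\tau):=\max\{r_\sharp,\ \tau\log^K\tau\}.
\]
If $u\in H^1(\R^d)$ has compact support in $\{|x|\ge\sfr(\tau)\}$ and $Lu=f+\nabla\cdot F$ in $\R^d\setminus\{0\}$, then
\begin{equation}\label{carl}
 \|u\|_\nu+\|\nabla u\|_{\nu+1}\le C\exp\Big(\frac{\tau}{\log\tau}\Big)\big(\|f\|_{\nu+2}+\|F\|_{\nu+1}\big).
\end{equation}
\end{theorem}

The condition on $\nu$ keeps the weight away from the homogeneities of harmonic functions, as for the Laplacian. The corollaries below hold almost surely, for all values of their parameters at once. For an integer $m\ge0$ we set $r_m:=\sfr(m+2d)$. The first corollary says that \eqref{fixed} holds with the constants of the Laplacian.

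\begin{corollary}[Large-scale analyticity]\label{cor1}
Let $m\ge0$ and $R\ge2r_m$, and let $u$ be $A$-harmonic in $B_R$. Then there is $p\in\cA_m$ such that
\begin{equation}\label{analytic}
 M(u-p,r)\le\Big(\frac{Cr}{R}\Big)^{m+\frac12}M(u,R)\qquad\text{for all }r_m\le r\le R/2 .
\end{equation}
\end{corollary}

For the Green's function $G$ of $L$ this gives a multipole expansion with $O(m^{d-1})$ terms. It converges geometrically up to order $m\sim r/\log^Kr$.

\begin{corollary}[Green's function]\label{cor2}
Let $m\ge0$ and $r\ge r_m$. Let $(p_j)$ be an $L^2(B_r)$-orthonormal basis of the restriction of $\cA_m$ to $B_r$, and let $q_j:=\int_{B_r}G(x,\cdot)p_j(x)\,dx$ be the corresponding multipole fields. Then for $|y|\ge4r$
\[
 \Big(\fint_{B_r}\Big|G(x,y)-\sum_jp_j(x)q_j(y)\Big|^2dx\Big)^{\frac12}\le\Big(\frac{Cr}{|y|}\Big)^{m+\frac12}|y|^{2-d}.
\]
\end{corollary}

\begin{corollary}[Unique continuation]\label{cor3}
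Let $u$ be $A$-harmonic in $B_R$, with $R\ge32r_\sharp$. Then
\begin{equation}\label{three}
 M(u,\tfrac R8)\le C\,M(u,\tfrac R{16})^{\frac14}M(u,R)^{\frac34}+C\exp\Big(-\frac{R}{C\log^KR}\Big)M(u,R).
\end{equation}
If moreover $M(u,R)\le e^NM(u,R/8)$ for some $N\ge2$, then
\begin{equation}\label{doubling}
 M(u,2r)\le e^{CN}M(u,r)\qquad\text{for all }C\,\sfr(N)\le r\le R/8 .
\end{equation}
\end{corollary}

\begin{corollary}[Liouville theorems]\label{cor4}
(i) If $u$ is $A$-harmonic in $\R^d$ and $\log_+M(u,R)=o(R/\log^KR)$, then $u$ is a limit in $L^2_{\rm loc}$ of elements of $\bigcup_m\cA_m$.

(ii) If $u$ is $A$-harmonic outside a ball and $\|u\|_{L^2(\R^d\setminus B_R)}$ decays faster than every power of $R$, then $\|u\|_{L^2(\R^d\setminus B_R)}\le\exp(-R/(C\log^KR))$ for all large $R$.
\end{corollary}

\begin{remark}
The range of orders is optimal up to the logarithm, at least for $d\ge4$, by the example used in \cite{AKS1}. Periodic fields satisfy our assumptions. Filonov's construction \cite{Filonov} gives a periodic field in $\R^3$ with a compactly supported eigenfunction $\psi$, say of eigenvalue $\mu>0$. Extend the field by the identity in the remaining variables. For a suitable period $z$, the solution $u=e^{\sqrt\mu x_4}\psi((x_1,x_2,x_3)-z)$ vanishes in $B_{R/16}$ and satisfies $0<M(u,R)\le e^{CR}M(u,R/8)$. So the last term in \eqref{three} cannot be smaller than $e^{-CR}$, and \eqref{doubling} can fail for $r\sim N$. We do not know whether some logarithm is necessary in the random case.
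\end{remark}

\begin{remark}
The proof of Theorem \ref{thm1} applies without change for $d=2$. Unlike the bounds of \cite{BG}, it does not cover systems, since it uses that the complex zeros of the homogenized symbol are simple. We do not track the dependence on $\lambda$; for this question at fixed order see \cite{AKL}.
\end{remark}

\section{Proof of Theorem \ref{thm1}}\label{sec:thm}

We first treat radii larger than a power of $\tau$, where a two-scale expansion suffices (Section \ref{sec:far}). For smaller radii we prove a local estimate with a quadratic weight. We reduce it to a statement about a weakly random lattice operator (Section \ref{sec:cg}), whose proof is the core of the paper (Section \ref{sec:lattice}). The local estimate loses a superpolynomial factor. This is harmless, because a slight convexification of the weight gains much more when the estimates are patched together (Section \ref{sec:patch}).

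Throughout we write $J:=\|f\|_{\nu+2}+\|F\|_{\nu+1}$. For a cut-off function $\chi$ we use the identity
\begin{equation}\label{cut}
 L(\chi u)=\big(\chi f-\nabla\chi\cdot F-\nabla\chi\cdot A\nabla u\big)+\nabla\cdot\big(\chi F-uA\nabla\chi\big).
\end{equation}
Suppose that $u$ has compact support in $\{|x|\ge r\}$. Apply \eqref{cut} with $\chi=1$ near that support and $|\nabla\chi|\le C/|x|$. This shows that, at the price of a constant factor in $J$, we may assume that $f$ and $F$ have compact support in $\{|x|\ge r/2\}$.

We need two auxiliary lemmas.

\begin{lemma}[Caccioppoli inequality]\label{lmcac}
Let $\tau\ge2$. Suppose that $|\nabla\Phi|\le2\tau/|x|$ and $Lu=f+\nabla\cdot F$ in $\{|x|>r/2\}$. Then
\[
 \int_{|x|>r}e^{2\Phi}|x|^2|\nabla u|^2\le C\int_{|x|>r/2}e^{2\Phi}\big(\tau^2u^2+|x|^4f^2+|x|^2|F|^2\big).
\]
\end{lemma}

\begin{proof}
On a ball $B_{|x|/(4\tau)}(x)$ the weight varies by a bounded factor. Apply the usual Caccioppoli inequality on a covering by such balls with bounded overlap, and sum.
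\end{proof}

\begin{lemma}\label{lmtree}
Let $H$ be a finite multigraph with $n$ edges, loops allowed, which becomes $4$-edge-connected after adding at most two edges. To every edge $e=(a,b)$ attach a matrix $K_e$ on $\Gamma\times\Gamma$ whose rows and columns have $\ell^2$-norm at most $\Lambda$. Then
\[
 \sum_{(z_a)}\prod_{e=(a,b)}|K_e(z_a,z_b)|\le\Lambda^n,
\]
where the position of one vertex is fixed and all other positions range over $\Gamma$.
\end{lemma}

\begin{proof}
We use the theorem of Tutte and Nash-Williams \cite{Tutte,NW}: a multigraph has two edge-disjoint spanning trees if, for every partition of its vertices into $j\ge2$ classes, at least $2j-2$ edges join different classes. A $4$-edge-connected graph has at least $2j$ such edges, so $H$ has two edge-disjoint spanning trees. Bound the factors outside these trees by $\Lambda$. Separate the two trees by the Cauchy--Schwarz inequality, and sum each of them from its leaves towards the fixed vertex.
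\end{proof}

\subsection{The estimate at large radii}\label{sec:far}

Let $r_\circ\ge1$ be the smallest radius such that $\int_{B_1(x)}|(\phi,\sigma)|^2\le|x|^{3/2}$ for all $|x|\ge r_\circ/8$. By \eqref{corr}, Markov's inequality and a union bound, $\Prob[r_\circ>t]\le C\exp(-t^{1/C})$.

\begin{lemma}\label{lmfar}
Let $\nu$ and $\tau$ be as in Theorem \ref{thm1}. If $u$ has compact support in $\{|x|\ge r\}$ with $r\ge\max\{r_\circ,C\tau^{12}\}$, then $\|u\|_\nu\le C\tau^3J$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be an even mollifier supported in $B_1$, and set
\[
 n:=\|\vartheta*u\|_\nu,\qquad g:=\vartheta*(|x|^{2\nu}\,\vartheta*u).
\]
Then $\int ug=n^2$, and $\|\nabla^jg\|_{-\nu}\le Cn$ for $j\le d$.

If $Y$ is a spherical harmonic of degree $j$, the operator $|x|^2\Delta$ multiplies $|x|^{a+i\xi}Y$ by $(a+i\xi-j)(a+i\xi+j+d-2)$. For $a=\nu+2-\frac d2\in\Z+\frac12$ this factor has modulus at least $\frac14$. By Plancherel's theorem in the variable $\log|x|$, there is therefore a solution of $-\Delta\psi=g$ in $\R^d\setminus\{0\}$ with $\|\psi\|_{-\nu-2}\le Cn$. We apply interior regularity, first on balls of radius $|x|/(4\tau)$ and then on unit balls. This shows that the functions $x\mapsto\sup_{B_1(x)}|\nabla^j\psi|$, $j=0,1,2$, have $\|\cdot\|_{j-\nu-2}$-norm at most $C\tau^2n$ on $\{|x|\ge r/8\}$.

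The two-scale expansion $\Psi:=\psi+\phi_i\partial_i\psi$ satisfies
\begin{equation}\label{twoscale}
 L\Psi=-\Delta\psi-\nabla\cdot h,\qquad h:=(\phi_iA-\sigma_i)\nabla\partial_i\psi .
\end{equation}
By the definition of $r_\circ$, on $\{|x|\ge r/4\}$ we have $\|\Psi\|_{-\nu-2}+\|h\|_{-\nu-3/4}\le C\tau^2n$. Lemma \ref{lmcac} then gives $\|\nabla\Psi\|_{-\nu-1}\le C\tau^3n$ on $\{|x|\ge r/2\}$. Testing \eqref{twoscale} with $u$ and the equation for $u$ with $\Psi$, we find
\[
 n^2=\int\big(f\Psi-F\cdot\nabla\Psi-\nabla u\cdot h\big)\le C\tau^3nJ+C\tau^2n\|\nabla u\|_{\nu+3/4}.
\]
Moreover $\|u\|_\nu\le n+C\|\nabla u\|_\nu$, and Lemma \ref{lmcac} gives $\|\nabla u\|_{\nu+3/4}\le Cr^{-1/4}(\tau\|u\|_\nu+J)$. Hence $\|u\|_\nu\le C\tau^3J+C\tau^3r^{-1/4}\|u\|_\nu$, and the last term can be absorbed.
\end{proof}

\subsection{Reduction to a weakly random lattice operator}\label{sec:cg}

In this subsection and the next, $k>0$ is a sufficiently small parameter and
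\begin{equation}\label{param}
 \delta:=k^{C_*},\qquad w:=k^{-2},\qquad e^{-1/k}\le\eta\le\delta,\qquad\ell:=k^{-2}\eta^{-1}.
\end{equation}
The exponent $C_*=C_*(d,\lambda)\ge20$ is chosen in Section \ref{sec:lattice}, and the constants $C$ there do not depend on it. We call a weight $\varphi$ \emph{admissible} if it is $3k$-Lipschitz on $\R^d$ and equals $\theta\cdot x+\frac12x\cdot Qx$ in $B_{5\ell}$, where $Q$ is symmetric and
\begin{equation}\label{adm}
 k\le|\theta|\le2k,\qquad|Q|\le\eta^2,\qquad
 \frac{\theta\cdot Q\theta}{|\theta|^2}+e\cdot Qe\ge k\eta^2\quad\text{for all unit vectors }e\perp\theta .
\end{equation}
Every polynomial satisfying \eqref{adm} is $3k$-Lipschitz in $B_{5\ell}$, and so it has an admissible extension. For an integer $\rho\ge1$ let $L_\rho:=-\nabla\cdot A(\rho\,\cdot)\nabla$.

\begin{proposition}\label{prloc}
There is $\alpha=\alpha(d,\lambda)>0$ with the following property. Let $\varphi$ be admissible and $\rho\ge\delta^{-3/\alpha}$. With probability at least $1-2e^{-1/k}$, every $u\in H^1$ supported in $B_{\ell/2}$ with $L_\rho u=f+\nabla\cdot F$ satisfies
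\[
 \|e^\varphi u\|\le e^{C/k}\big(\|e^\varphi f\|+\|e^\varphi F\|\big).
\]
\end{proposition}

We now reduce this proposition to a discrete statement, Proposition \ref{prlat} below.

\step{1} Coarse-graining. Let $I:L^2(\R^d)\to\ell^2(\Gamma)$ be the averaging operator $Iu(x):=\int_{x+\square}u$. By Poincar\'e's inequality, $L_\rho+I^*I$ is coercive on $H^1(\R^d)$. Let $S$ be its inverse. Conjugation with $e^{\varphi}$ perturbs the bilinear form by $O(\|\nabla\varphi\|_\infty)$. Hence there is $c_0=c_0(d,\lambda)>0$ such that
\begin{equation}\label{CT}
 \|e^\varphi S(f+\nabla\cdot F)\|_{H^1}\le C\big(\|e^\varphi f\|+\|e^\varphi F\|\big)\qquad\text{whenever }\|\nabla\varphi\|_\infty\le c_0 .
\end{equation}
We define the lattice operator $\cP:=1-ISI^*$. By \eqref{CT}, $|\cP_{xy}|\le Ce^{-c_0|x-y|}$. If $u\in H^1$ and $L_\rho u=f+\nabla\cdot F$, then
\begin{equation}\label{exact}
 u=S(f+\nabla\cdot F)+SI^*Iu,\qquad \cP Iu=IS(f+\nabla\cdot F).
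\end{equation}

The same construction for $-\Delta$ gives operators $\bar S$ and $\bar\cP$. The latter is a Fourier multiplier $\sfp(D)$ on $\ell^2(\Gamma)$. Its symbol, on the torus $\R^d/\Gamma^*$, is
\[
 \sfp(\xi)=\Big(1+\sum_{j\in\Gamma^*}\frac{|\widehat{1_\square}(\xi+j)|^2}{|\xi+j|^2}\Big)^{-1}.
\]
Since its kernel decays exponentially, $\sfp$ is analytic in a strip. The formula shows that
\begin{equation}\label{symbol}
 \sfp(\xi)>0\ \text{ for real }\xi\notin\Gamma^*,\qquad \sfp(\xi)=\xi\cdot\xi+O(|\xi|^4)\ \text{ near }0,
\end{equation}
and by analyticity the expansion also holds for complex $\xi$.

\step{2} Homogenization. We claim that for some $\alpha>0$ and every $y\in\Gamma$
\begin{equation}\label{hom}
 \Prob\Big[\sup_x|\cP_{xy}-\bar\cP_{xy}|>\rho^{-\alpha}\Big]\le C\exp(-\rho^\alpha).
\end{equation}
By stationarity we may take $y=0$. Let $\bar u:=\bar S1_\square$, and let $\bar u_s$ be its mollification on a scale $s\le1$. By \eqref{CT} and elliptic regularity,
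\[
 \|\bar u-\bar u_s\|_{H^1}\le Cs,\qquad|\nabla\bar u_s|+|\nabla^2\bar u_s|\le Cs^{-d/2}e^{-c_0|x|}.
\]
We apply $L_\rho+I^*I$ to $\bar u_s+\rho^{-1}\phi_i(\rho\,\cdot)\partial_i\bar u_s$ and use \eqref{twoscale} and coercivity. This gives
\[
 \|S1_\square-\bar u\|\le Cs+Cs^{-d/2}\rho^{-1}\big\|e^{-c_0|x|}(\phi,\sigma)(\rho\,\cdot)\big\|.
\]
Take $s=\rho^{-1/(4d)}$. By \eqref{corr}, the right-hand side has $L^q(\Prob)$-norm at most $Cq^C\rho^{-1/(4d)}$. Markov's inequality with $q$ a small power of $\rho$ yields \eqref{hom}.

\step{3} Truncation. Let $\cP^x$ be defined like $\cP$, with $A(\rho\,\cdot)$ replaced by the identity outside $B_w(x)$. The resolvent identity and \eqref{CT} give $|\cP_{xy}-\cP^x_{xy}|\le Ce^{-c_0w}$. We set $W_{xy}:=\bar\cP_{xy}-\cP^x_{xy}$ if $|x-y|\le w$ and this number has modulus at most $\delta e^{-c_0|x-y|/2}$. Otherwise we set $W_{xy}:=0$. The real random matrix $W$ has the following properties:
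\begin{equation}\label{W}
\begin{minipage}{0.85\textwidth}
its law is invariant under translations by $\Gamma$; $|W_{xy}|\le\delta e^{-c_0|x-y|/2}$; $W_{xy}=0$ for $|x-y|>w$; and the rows indexed by two sets at distance more than $3w$ are independent.
\end{minipage}
\end{equation}

\begin{proposition}\label{prlat}
Let $\varphi$ be admissible and let $W$ satisfy \eqref{W}. With probability at least $1-e^{-1/k}$,
\[
 \|v\|\le e^{C/k}\big\|e^\varphi(\sfp(D)-W)e^{-\varphi}v\big\|\qquad\text{for all }v\in\ell^2(\Gamma)\text{ supported in }B_\ell .
\]
\end{proposition}

Assume this for the moment. Since $\rho^{-\alpha}\le\delta^3$, estimate \eqref{hom} shows that, outside an event of probability $C\ell^d\exp(-\delta^{-3})\le e^{-1/k}$, we have $|\cP_{xy}-\bar\cP_{xy}|\le\delta^3$ for all $y\in B_\ell$ and all $x$. For such $y$ the size restriction in the definition of $W_{xy}$ is then inactive, because $\bar\cP_{xy}-\cP^x_{xy}$ is bounded both by $2\delta^3$ and by $Ce^{-c_0|x-y|}$. Thus
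\[
 |(\cP-\sfp(D)+W)_{xy}|\le Ce^{-c_0\max\{w,|x-y|\}}\qquad\text{for }y\in B_\ell .
\]
After conjugation with $e^\varphi$, this error has norm at most $Ce^{-c_0w/2}$, which is much smaller than $e^{-C/k}$. So the estimate of Proposition \ref{prlat} also holds for $\cP$. We apply it to $v=e^\varphi Iu$, and Proposition \ref{prloc} follows from \eqref{exact} and \eqref{CT}.

\subsection{Proof of Proposition \ref{prlat}}\label{sec:lattice}

Let $\Pi_j$ denote multiplication by the indicator function of $B_{j\ell}$, and set
\[
 P_0:=e^\varphi\sfp(D)e^{-\varphi},\qquad V:=\Pi_2e^\varphi We^{-\varphi}\Pi_2,\qquad N:=\lceil1/k\rceil .
\]
Then $|V_{xy}|\le\delta e^{-c_0|x-y|/4}$, and we have to bound $(P_0-V)v$ from below for $v=\Pi_1v$.

In Steps 1 and 2 we construct a Green's function of $P_0-\Sigma$, for every deterministic $\Sigma$ that is small and almost a convolution. In Steps 3 and 4 we choose $\Sigma$ to be the self-energy of $V$ with respect to this Green's function. In Steps 5 and 6 we expand in $V-\Sigma$ up to order $N$.

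For a complex matrix $\Sigma=\Pi_2\Sigma\Pi_2$, let $\Sigma^\flat$ be the convolution with its column at the origin, that is, $\Sigma^\flat_{xy}:=\Sigma_{x-y,0}$. Let $\mathcal K$ be the set of all such matrices with
\begin{equation}\label{K}
 \|\Sigma\|\le1,\qquad\sum_x(1+|x|)|\Sigma_{x0}|\le k^4,\qquad\|(\Sigma-\Sigma^\flat)\Pi_1\|\le k^4\eta .
\end{equation}
This is a nonempty compact convex set of finite dimension. Until the end of Step 3 we fix $\Sigma\in\mathcal K$.

\step{1} The subelliptic estimate. Let $\varsigma$ be the symbol of $\Sigma^\flat$, so that $|\varsigma|,|\nabla\varsigma|\le k^4$. We define
\[
 \tilde P:=\big(P_0-\Sigma^\flat-(\Sigma-\Sigma^\flat)\Pi_1\big)\Pi_4,\qquad
 \sfq(\xi):=\sfp(\xi+i\theta)-\varsigma(\xi).
\]
Note that $\tilde P\Pi_1=(P_0-\Sigma)\Pi_1$. We claim that
\begin{align}
 |\{|\sfq|\le s\}|&\le k^{-C}s^2&&\text{for all }s>0,\label{vol}\\
 \|\tilde Pv\|&\ge k^2\eta\|v\|&&\text{for all }v=\Pi_4v .\label{sub}
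\end{align}

Let $Z:=\{|\sfq|\le k^4\}$. By \eqref{symbol}, on $Z$ we have $|\xi|\le Ck$, and then $\big||\xi|^2-|\theta|^2\big|+|\xi\cdot\theta|\le Ck^4$. So $Z$ lies within distance $Ck^3$ of the sphere $\{|\xi|=|\theta|,\ \xi\perp\theta\}$. In this neighborhood both $\nabla\sfq(\xi)$ and $\nabla\sfp(\xi+i\theta)$ equal $2(\xi+i\theta)+O(k^3)$.

Write $\xi=a_1\theta/|\theta|+a_2e$ with $a_2>0$ and $e\perp\theta$ a unit vector. For fixed $e$, the map $(a_1,a_2)\mapsto\sfq\in\mathbb C$ has differential $2|\theta|(i\,da_1+da_2)+O(k^3)$ on the disc of radius $Ck^3$ about $(0,|\theta|)$. It therefore multiplies distances by at least $k$. This gives \eqref{vol} for $s\le k^4$, and for larger $s$ the bound is trivial.

We turn to \eqref{sub}. For $x,y\in B_{5\ell}$,
\[
 \varphi(x)-\varphi(y)=(\theta+Qy)\cdot(x-y)+O(\eta^2|x-y|^2).
\]
We insert this into the exponentially decaying kernel of $P_0$. With $b(\xi):=Q\nabla\sfp(\xi+i\theta)$ and $T:=\sfq(D)+i\,b(D)\cdot x$, we obtain
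\begin{equation}\label{T}
 \|\tilde P-T\Pi_4\|\le C(\eta^2+\eta^4\ell^2)+k^4\eta\le2k^4\eta,\qquad\|(T-\sfq(D))\Pi_4\|\le C\eta^2\ell=C\eta k^{-2}.
\end{equation}
Let $v=\Pi_4v$. Since $[x_j,f(D)]=i(\partial_jf)(D)$, we have
\[
 \|Tv\|^2\ge(v,[T^*,T]v)\ge(v,c(D)v)-C\eta^4\ell\|v\|^2,\qquad c:=2\operatorname{Re}\big(\overline{\nabla\sfq}\cdot b\big).
\]
Everywhere $|c|\le C\eta^2$. On $Z$, condition \eqref{adm} gives
\[
 c=8(\xi\cdot Q\xi+\theta\cdot Q\theta)+O(k^4\eta^2)\ge7k^3\eta^2 .
\]
The part of $v$ with frequencies outside $Z$ has norm at most $k^{-4}\|\sfq(D)v\|\le k^{-4}\|Tv\|+C\eta k^{-6}\|v\|$. Altogether
\[
 (1+C\eta^2k^{-8})\|Tv\|^2\ge\big(7k^3-C\eta k^{-2}-C\eta^2k^{-12}\big)\eta^2\|v\|^2 .
\]
As $\eta\le k^{20}$, we get $\|Tv\|\ge k^{3/2}\eta\|v\|$. Together with \eqref{T} this proves \eqref{sub}.

\step{2} The Green's function. Let $\sG_1:=\sfg(D)$, where $\sfg:=\bar\sfq/(|\sfq|^2+\eta^2)$. From \eqref{vol} and $\log(1/\eta)\le1/k$ we obtain $\int(|\sfq|^2+\eta^2)^{-1}\le k^{-C}$, and
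\[
 \|\sfg\|_{L^2}+\|\nabla\sfg\|_{L^1}\le k^{-C},\qquad\|1-\sfg\sfq\|_{L^2}\le k^{-C}\eta,\qquad\|\sfg\|_{L^\infty}\le\eta^{-1}.
\]
In particular, the rows and columns of $\sG_1$ have $\ell^2$-norm at most $k^{-C}$, and $|x-y||(\sG_1)_{xy}|\le k^{-C}$.

By \eqref{T}, $Y:=\tilde P-\sfq(D)\Pi_4$ has norm at most $k^{-C}\eta$. Hence
\[
 E:=\Pi_4-\sG_1\tilde P=(1-\sfg\sfq)(D)\Pi_4-\sG_1Y
\]
satisfies $\|E\|\le k^{-C}$, and its rows have $\ell^2$-norm at most $k^{-C}\eta$.

Let $\sG_*:=(\tilde P^*\tilde P)^{-1}\tilde P^*$, the inverse being taken on the range of $\Pi_4$. By \eqref{sub}, $\sG_*\tilde P=\Pi_4$ and $\|\sG_*\|\le k^{-2}\eta^{-1}$. The columns of $\sG_*$ are much smaller than its norm. To see this, let $y\in B_{2\ell}$ and let $1_y$ be the corresponding unit vector. Let $\chi$ be an $\ell^{-1}$-Lipschitz cut-off function for $B_{2\ell}$ in $B_{4\ell}$. The kernel of $\sfq(D)$ has a bounded first moment, so $\|[\sfq(D),\chi]\|\le C/\ell$. Therefore
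\[
 \tilde P\chi\sG_11_y-1_y=-\chi\,(1-\sfg\sfq)(D)1_y+[\sfq(D),\chi]\sG_11_y+Y\chi\sG_11_y
\]
has norm at most $k^{-C}\eta$. Applying $\sG_*$, we get $\|\sG_*1_y\|\le k^{-C}$.

We now define $\sG:=\sG_1+E\sG_*$ and $\sG':=\Pi_2\sG\Pi_2$. These depend continuously on $\Sigma$, and
\begin{equation}\label{left}
 \sG(P_0-\Sigma)\Pi_1=\Pi_1,\qquad\|\sG\|\le k^{-C}\eta^{-1}.
\end{equation}
By the bounds above, with $\Lambda=k^{-C}$,
\begin{equation}\label{G}
\begin{minipage}{0.85\textwidth}
the rows and columns of $\sG'$ and $\sG_1$ have $\ell^2$-norm at most $\Lambda$; the entries of both, multiplied by $|x-y|$, are at most $\Lambda$; and $|(\sG'-\sG_1)_{xy}|\le\Lambda\eta$ for $x,y\in B_{2\ell}$.
\end{minipage}
\end{equation}
For the decay of $\sG'$ we used that $|x-y|\eta\le4k^{-2}$ in $B_{2\ell}$.

\step{3} The self-energy. Let $\kappa$ denote the joint cumulant. For a partition $\pi$ of $\{1,\dots,n\}$ we define the deterministic matrix
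\begin{equation}\label{diag}
 (X_\pi)_{xy}:=\sum\ \prod_{a\in\pi}\kappa\big(V_{x_iy_i}:i\in a\big)\prod_{i=1}^{n-1}\sG'_{y_ix_{i+1}},
\end{equation}
where the sum is over all $x_i,y_i\in\Gamma$ with $x_1=x$ and $y_n=y$. An \emph{insertion} of $\pi$ is a nonempty interval of consecutive indices that is a union of blocks. We call $\pi$ \emph{connected} if its only insertion is $\{1,\dots,n\}$, and we set
\[
 \Sigma_n:=\sum_{\pi\text{ connected}}X_\pi .
\]

Let $\|\cdot\|_S$ be the supremum of the $\ell^1$-norms of the rows and columns of a matrix. It dominates the operator norm. We claim that for connected $\pi$ and $n\le N$:
\begin{itemize}
\item[(a)] $\|X_\pi\|_S\le(k^{-C}\delta)^n$, even with absolute values inside the sum \eqref{diag};
\item[(b)] if one of the factors $\sG'$ is replaced by any matrix with entries at most $\epsilon$ in modulus, the bound becomes $\epsilon(k^{-C}\delta)^n$.
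\end{itemize}
Both claims remain true if some factors $\sG'$ are replaced by $\sG_1$, or if $V$ is replaced by the stationary matrix $V^0_{xy}:=e^{\theta\cdot(x-y)}W_{xy}$.

To prove this, consider the multigraph whose vertices are the blocks of $\pi$, with one edge from the block of $i$ to the block of $i+1$ for each $i<n$. After adding the edge from $n$ to $1$ it becomes a closed walk, so every cut contains a positive even number of edges. If a cut contained only two, both of its sides would be cyclic intervals, and one of them would be a proper insertion. Hence the closed graph is $4$-edge-connected. Lemma \ref{lmtree} thus applies to the open graph, and also to the open graph with any one edge deleted.

A cumulant of $j$ entries of $V$ is at most $j^j\delta^j$ in modulus. By \eqref{W} it vanishes unless all the points $x_i,y_i$ involved lie within distance $Cwj$ of one another. In every block we choose one of these points as its position. In the block containing the fixed external point $x_1$ or $y_n$ we choose that point. There are at most $(Cwn)^{2dn}$ choices for the offsets of the remaining points. For each choice we sum over the positions by Lemma \ref{lmtree} and \eqref{G}; in case (b) we first bound the exceptional factor by $\epsilon$ and delete its edge. Since $n$, $w$ and $\Lambda$ are at most $k^{-C}$, this proves (a) and (b).

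There are at most $n^n$ partitions. Moreover $|x_1-y_n|\le nw+\sum_i|y_i-x_{i+1}|$, and by \eqref{G} each term of the last sum is covered by (b). We conclude that
\begin{equation}\label{S1}
 \|\Sigma_n\|_S+\sum_x|x||(\Sigma_n)_{x0}|\le(k^{-C}\delta)^n .
\end{equation}

Next, let $\Sigma_n^0$ be defined like $\Sigma_n$, with $V^0$ and $\sG_1$ in place of $V$ and $\sG'$. By stationarity it is a convolution. We claim that
\begin{equation}\label{S2}
 \|(\Sigma_n-\Sigma_n^0)\Pi_1\|_S\le\eta\,(k^{-C}\delta)^n .
\end{equation}
We pass from $\Sigma_n^0\Pi_1$ to $\Sigma_n\Pi_1$ in three stages.
\begin{itemize}
\item First we restrict all points to $B_{2\ell}$. In a discarded term, $y_n\in B_\ell$ while some point lies outside $B_{2\ell}$. Then $|y_i-x_{i+1}|\ge\ell/(2n)$ for some $i$. The corresponding factor $\sG_1$ is at most $2n\Lambda/\ell\le k^{-C}\eta$, and (b) applies.
\item Then we replace $\sG_1$ by $\sG'$, one factor at a time. By \eqref{G}, each difference is covered by (b) with $\epsilon=\Lambda\eta$.
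\item Finally we replace $V^0$ by $V$. This multiplies each term by a deterministic factor $1+O(n\eta^2\ell w)=1+O(\eta k^{-5})$, and (a) applies.
\end{itemize}
This proves \eqref{S2}.

\step{4} The choice of $\Sigma$. Let $\mathcal F(\Sigma):=\sum_{n=1}^N\Sigma_n$. This is a continuous function of $\Sigma\in\mathcal K$, through $\sG'$. We fix $C_*$ so large that $k^{-C}\delta\le k^5$ for the constants $C$ in \eqref{S1}, in \eqref{S2}, and in \eqref{U} below.

By \eqref{S1}, $\mathcal F(\Sigma)$ satisfies the first two conditions in \eqref{K}. By \eqref{S2}, the operators $\mathcal F(\Sigma)\Pi_1$ and $\mathcal F(\Sigma)^\flat\Pi_1$ are both within $2k^5\eta$ of $\sum_n\Sigma_n^0\Pi_1$; for the second one we use \eqref{S2} for the column at the origin. So the third condition holds too. Brouwer's theorem now gives $\Sigma\in\mathcal K$ with
\begin{equation}\label{fp}
 \Sigma=\sum_{n=1}^N\Sigma_n .
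\end{equation}
We fix this $\Sigma$ from now on. Both $\Sigma$ and $\sG$ are deterministic.

\step{5} The renormalized expansion. We define $U_0:=1$ and, for $1\le n\le N$,
\begin{equation}\label{rec}
 U_n:=U_{n-1}\sG'V-\sum_{j=1}^nU_{n-j}\sG'\Sigma_j .
\end{equation}
Then $U_n=\sG'\hat U_n$, where $\hat U_n$ has the following description. Start from the product $V\sG'V\cdots\sG'V$ with $n$ factors $V$. Choose a family $\mathcal I$ of disjoint intervals in $\{1,\dots,n\}$, and for each interval, of length $j$ say, replace the corresponding subproduct by $\Sigma_j$. Sum over all $\mathcal I$ with the sign $(-1)^{|\mathcal I|}$. We claim that
\begin{equation}\label{U}
 \sum_y\en{|(\hat U_n)_{xy}|^2}\le(k^{-C}\delta)^{2n}\qquad\text{for all }x .
\end{equation}

We label the factors of $\hat U_n$ by the string $1,\dots,n$, and those of its complex conjugate by a second string $1',\dots,n'$. We expand each $\Sigma_j$ according to its definition, and the expectation of the remaining factors $V$ into cumulants. The result is a sum over partitions $\pi$ of the $2n$ indices. The term of $\pi$ is given by the analogue of \eqref{diag}, with $x_1=x_{1'}=x$ and $y_n=y_{n'}=y$, multiplied by $\sum_{\mathcal I}(-1)^{|\mathcal I|}$. Here $\mathcal I$ runs over the families of disjoint intervals, each inside one string, that are insertions of $\pi$ and on which $\pi$ is connected.

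These intervals are exactly the minimal insertions of $\pi$. Distinct minimal insertions are disjoint, because a nonempty intersection of two insertions is an insertion. So $\mathcal I$ runs over \emph{all} subsets of the set of minimal insertions. The alternating sum vanishes unless this set is empty. Hence only partitions with no insertion in either string contribute.

Let $\pi$ be such a partition. We merge the blocks of $1$ and $1'$ into a vertex $a$, and those of $n$ and $n'$ into a vertex $a'$; possibly $a=a'$. The remaining blocks are the other vertices, and the $2n-2$ factors $\sG'$ and $\overline{\sG'}$ are the edges. After adding two edges from $a$ to $a'$, this graph is $4$-edge-connected:
\begin{itemize}
\item A cut separating $a$ from $a'$ is crossed by both strings and by both added edges.
\item Any other cut is crossed an even number of times by each string, and at least once in total. If it were crossed only twice, the side not containing $a$ would be an insertion.
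\end{itemize}
All points belonging to one vertex lie within distance $Cwn$ of one another. We may therefore count offsets and partitions and apply Lemma \ref{lmtree} exactly as in Step 3. This proves \eqref{U}.

\step{6} Conclusion. The number of lattice points in $B_{2\ell}$ and the norm $\|\sG\|$ are at most $e^{C/k}$. We bound $\|\hat U_n\|$ by the Hilbert--Schmidt norm and use \eqref{U} and Markov's inequality. With probability at least $1-e^{-1/k}$,
\[
 \|U_n\|\le e^{C/k}k^n\qquad\text{for all }0\le n\le N .
\]
Let $U:=\sum_{n=0}^NU_n$. By \eqref{fp} and \eqref{rec},
\[
 U\big(1-\sG'(V-\Sigma)\big)-1=-U_N\sG'V+\sum_{\substack{n,j\le N\\ n+j>N}}U_n\sG'\Sigma_j .
\]
Since $\|V\|\le k$ and $\|\Sigma_j\|\le k^j$, the right-hand side has norm at most $e^{C/k}k^{N}$. For small $k$ this is less than $\frac12$.

Now let $v=\Pi_1v$. By \eqref{left}, $\Pi_2\sG(P_0-V)v=v-\sG'(V-\Sigma)v$. Therefore
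\[
 \|v\|\le2\|U\Pi_2\sG(P_0-V)v\|\le e^{C/k}\|(P_0-V)v\|.
\]
Since $Vv=e^\varphi We^{-\varphi}v$, this proves Proposition \ref{prlat}, and with it Proposition \ref{prloc}. \qed

\subsection{Proof of \eqref{carl}}\label{sec:patch}

In Steps 1 to 3 we assume that $\tau$ is larger than a constant depending on $d$ and $\lambda$. We set $K:=12C_*/\alpha+8$ and
\[
 k:=\log^{-4}\tau,\qquad\beta:=10^{-3}\log^{-3}\tau,\qquad R_1:=\tau^{20},\qquad R_2:=R_1(1-k^{-2}\tau^{-1/2}).
\]
We use the convexified weight
\[
 \Phi(x):=\nu\log|x|+\frac{\beta\tau}2\Big(\log_+\frac{R_1}{|x|}\Big)^2 .
\]
For $|x|\ge1$ it satisfies
\begin{equation}\label{Phi}
 0\le\Phi-\nu\log|x|\le\frac{\tau}{5\log\tau},\qquad\frac\tau2\le|x||\nabla\Phi|\le2\tau .
\end{equation}
Let $u$ be as in the theorem, and set $J_\Phi:=\|e^\Phi|x|^2f\|+\|e^\Phi|x|F\|$. By Lemma \ref{lmcac},
\begin{equation}\label{grad}
 \|e^\Phi|x|\nabla u\|\le C\big(\tau\|e^\Phi u\|+J_\Phi\big).
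\end{equation}

\step{1} Local weights. Let $y\in\Gamma$ with $\frac12\tau\log^K\tau\le|y|\le R_2$. Let $\varphi_y$ be the second order Taylor polynomial of $\Phi-\Phi(y)$ at $y$, minus $\frac{\beta\tau}{8|y|^2}|x-y|^2$. For every unit vector $e\perp y$, a direct computation gives
\[
 \frac{y\cdot\nabla^2\Phi(y)y}{|y|^2}+e\cdot\nabla^2\Phi(y)e=\frac{\beta\tau}{|y|^2}.
\]
The same expression for $\varphi_y$ equals half of this value.

Choose an integer $\rho$ with $k\le\rho|\nabla\Phi(y)|\le2k$. Then $\rho$ is comparable to $k|y|/\tau$, and $\rho\ge\delta^{-3/\alpha}$ by the choice of $K$. Set $\eta:=2\rho\sqrt\tau/|y|$. This is comparable to $k\tau^{-1/2}$, so \eqref{param} holds. Since $\beta/8\ge k$, the polynomial $\varphi_y(y+\rho\,\cdot)$ satisfies \eqref{adm}.

By stationarity, Proposition \ref{prloc} applies to $A(y+\rho\,\cdot)$ with this weight. There are at most $C\tau^{20d}$ points $y$. Its conclusion therefore holds for all of them on an event $\Omega_\nu$ with
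\begin{equation}\label{Omega}
 \Prob[\Omega_\nu^c]\le C\tau^{20d}\exp(-\log^4\tau).
\end{equation}

\step{2} Radii below $R_2$. We work on $\Omega_\nu$. The ball $B_{\rho\ell}(y)$ has radius $\frac12k^{-2}\tau^{-1/2}|y|$ and is contained in $B_{R_1}$. In it $|\nabla^3\Phi|\le C\tau|y|^{-3}$, so the Taylor remainder is at most $Ck^{-6}\tau^{-1/2}\le1$. In this ball we thus have $\varphi_y\le\Phi-\Phi(y)+1$, and
\[
 \varphi_y\le\Phi-\Phi(y)+1-\frac{\beta k^{-4}}{512}\le\Phi-\Phi(y)-k^{-2}\qquad\text{where }|x-y|\ge\rho\ell/4 .
\]
On the cell $y+\square$ we have $\varphi_y\ge\Phi-\Phi(y)-C$.

We apply Proposition \ref{prloc} to $\chi u$, where $\chi$ is a cut-off function for $B_{\rho\ell/4}(y)$ in $B_{\rho\ell/2}(y)$. All powers of $\tau$, including those caused by rescaling, are absorbed into $e^{C/k}$. By \eqref{cut} and \eqref{grad},
\begin{equation}\label{near}
 \|e^\Phi u\|_{L^2(y+\square)}\le e^{C/k}\big(J_\Phi+e^{-k^{-2}}\|e^\Phi u\|\big).
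\end{equation}
These cells cover the part of the support of $u$ that lies in $B_{R_2-C}$.

\step{3} Radii above $R_2-C$. In this region $\Phi\le\nu\log|x|+k^{-4}$. Let $\chi$ vanish in $B_{R_1/4}$ and equal $1$ outside $B_{R_1/2}$. On the support of $\nabla\chi$ we have $|x|^\nu\le e^{\Phi-\beta\tau/5}$. Provided that $r_\sharp\ge r_\circ$, Lemma \ref{lmfar} applies to $\chi u$. With \eqref{cut} and \eqref{grad} it gives
\begin{equation}\label{far}
 \|e^\Phi u\|_{L^2(\R^d\setminus B_{R_2-C})}\le C\tau^4e^{k^{-4}}\big(J_\Phi+e^{-\beta\tau/5}\|e^\Phi u\|\big).
\end{equation}
We sum \eqref{near} over $y$ and add \eqref{far}. For large $\tau$ the total coefficient of $\|e^\Phi u\|$ on the right is less than $\frac12$. Hence $\|e^\Phi u\|\le e^{2k^{-4}}J_\Phi$. Since $k^{-4}=\log^{16}\tau$, estimate \eqref{carl} follows from \eqref{Phi} and \eqref{grad}.

\step{4} The minimal radius. Let $\tau_*$ be the smallest integer, not less than the constant required above, such that $\Omega_\nu$ holds whenever $2+|\nu|\ge\tau_*$. By \eqref{Omega}, $\Prob[\tau_*>t]\le C\exp(-\frac12\log^4t)$. We set
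\[
 r_\sharp:=\max\big\{r_\circ,\ C\tau_*^{12},\ 2d\log^K(2d)\big\},
\]
which satisfies \eqref{tail}. For $\tau\ge\tau_*$ we have just proved \eqref{carl}. For $\tau<\tau_*$ it follows from Lemmas \ref{lmfar} and \ref{lmcac}. This completes the proof of Theorem \ref{thm1}. \qed

\section{Proof of the corollaries}\label{sec:cor}

Throughout we write $\mu:=m+\frac12$. All exponents $\nu$ used below satisfy $\nu+\frac{d+1}2\in\Z$ and $\tau\le m+2d$. So \eqref{carl} holds for functions supported outside $B_{r_m}$, and its constant is at most $C2^\mu$.

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}

If $R<4r_m$ we may take $p=0$, so we assume $R\ge4r_m$.

\step{1} Duality. Let $\nu:=\mu+\frac d2-2\ge0$. Let $\chi$ be a cut-off function for $B_{R/2}$ in $B_{3R/4}$, and set $T:=L(\chi u)$. By \eqref{cut} and Caccioppoli's inequality, every test function $\zeta$ satisfies
\begin{equation}\label{Tb}
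 |T(\zeta)|\le C2^\mu R^{-\mu}M(u,R)\big(\|\zeta\|_\nu+\|\nabla\zeta\|_{\nu+1}\big).
\end{equation}
Let $\mathcal Y$ be the Hilbert space of all $v\in H^1_{\rm loc}(\R^d\setminus\{0\})$ for which $\|v\|_{\mathcal Y}^2:=\|v\|^2_{-\nu-2}+\|\nabla v\|^2_{-\nu-1}$ is finite. Every element of $\mathcal Y^*$ can be written as $f+\nabla\cdot F$, with $\|f\|_{\nu+2}+\|F\|_{\nu+1}$ at most twice its norm. Hence \eqref{carl} and \eqref{Tb} give
\[
 |T(\zeta)|\le C4^\mu R^{-\mu}M(u,R)\,\|L\zeta\|_{\mathcal Y^*}
\]
for all $\zeta\in H^1$ with compact support in $\{|x|>r_m\}$. By the Hahn--Banach theorem there is $v\in\mathcal Y$ with
\begin{equation}\label{v}
 Lv=T\ \text{ in }\{|x|>r_m\},\qquad\|v\|_{\mathcal Y}\le C4^\mu R^{-\mu}M(u,R).
\end{equation}

\step{2} Filling the hole. Let $\chi_0$ vanish near $\overline{B_{r_m}}$ and equal $1$ outside $B_{2r_m}$, with $|\nabla\chi_0|\le C/r_m$. Since $\nu+2=\mu+\frac d2$, we have $M(\chi_0v,r)\le Cr^\mu\|v\|_{\mathcal Y}$ for all $r$. By \eqref{cut},
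\[
 L(\chi_0v)=T+T_0,\qquad T_0:=-\nabla\chi_0\cdot A\nabla v-\nabla\cdot(vA\nabla\chi_0).
\]
Let $v_0\in L^{2d/(d-2)}(\R^d)$ be the finite energy solution of $Lv_0=T_0$. The energy estimate and Sobolev's inequality give $\|\nabla v_0\|\le C(2r_m)^{\mu+d/2-1}\|v\|_{\mathcal Y}$. Therefore $M(v_0,r)\le C(2r)^\mu\|v\|_{\mathcal Y}$ for $r\ge r_m$.

The function $p:=\chi u-\chi_0v+v_0$ is $A$-harmonic in $\R^d$, and $M(p,r)=O(r^\mu)$. So $p\in\cA_m$. In $B_{R/2}$ we have $u-p=\chi_0v-v_0$, and \eqref{analytic} follows from \eqref{v}. This proves Corollary \ref{cor1}.

\step{3} The Green's function. We apply Corollary \ref{cor1} to $u=G(\cdot,y)$ with $R=|y|/2$, and use the classical bound $0\le G(x,y)\le C|x-y|^{2-d}$ of \cite{LSW}. The sum $\sum_jp_j\,q_j(y)$ is the orthogonal projection of $u$ onto $\cA_m$ in $L^2(B_r)$. It is thus at least as close to $u$ as $p$ is, and Corollary \ref{cor2} follows.

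\subsection{Proof of Corollary \ref{cor3}}

We write $M(r):=M(u,r)$. Let $2r_m\le s\le t\le R/2$. Let $\chi$ equal $1$ in $B_{R/2}\setminus B_{3s/4}$ and vanish outside $B_{3R/4}\setminus B_{s/2}$. We apply \eqref{carl} with $\nu=-\mu-\frac d2$ to $\chi u$. By \eqref{cut} and Caccioppoli's inequality,
\begin{equation}\label{3b}
 M(t)\le C\Big(\frac{4t}{s}\Big)^\mu M(s)+C\Big(\frac{4t}{R}\Big)^\mu M(R).
\end{equation}

For $s=R/16$ and $t=R/8$ this reads $M(R/8)\le C8^\mu M(R/16)+C2^{-\mu}M(R)$. It is valid for all integers $0\le m\le R/(C\log^KR)$. We choose $m$ so that $16^\mu$ is comparable to $M(R)/M(R/16)$ if this is allowed, and we take the largest allowed $m$ otherwise. This gives \eqref{three}.

Now assume $M(R)\le e^NM(R/8)$. We choose $m$ with $N\le m\le CN$ so large that, for $t=R/8$, the last term of \eqref{3b} is at most $\frac12M(R/8)$. Then $2r_m\le C\sfr(N)$, and
\[
 M(R)\le Ce^N\Big(\frac R{2r}\Big)^\mu M(r)\qquad\text{for }2r_m\le r\le R/8 .
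\]
Inserting this into \eqref{3b} with $s=r$ and $t=2r$, we get $M(2r)\le C(8^\mu+4^\mu e^N)M(r)$. This is \eqref{doubling}.

\subsection{Proof of Corollary \ref{cor4}}

For (i), we apply \eqref{analytic} with $r=r_m$ and $R=eCr_m$, where $C\ge1$ is the constant in that estimate. By assumption $M(u,R)\le e^{o(m)}$. So there are $p_m\in\cA_m$ with $\|u-p_m\|_{L^2(B_{r_m})}\le Cr_m^{d/2}e^{-m+o(m)}$, which tends to zero.

For (ii), let $R$ be large, and let $m$ be the largest integer with $r_m\le R/16$. Let $\chi$ vanish in $B_{R/16}$ and equal $1$ outside $B_{R/8}$. Since $u$ decays faster than every power, \eqref{carl} with $\nu=\mu-\frac d2>0$ applies to $\chi u$, after cutting off at infinity and passing to the limit. It gives
\[
 R^\nu\|u\|_{L^2(\R^d\setminus B_R)}\le C2^\mu(R/8)^\nu\|u\|_{L^2(\R^d\setminus B_{R/32})}.
\]
The last norm tends to zero, and $m\ge R/(C\log^KR)$. This proves (ii). \qed

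\begin{thebibliography}{99}
\small

\bibitem{AKL} S. Armstrong, T. Kuusi, and A. Loher, \emph{Homogenization at a polynomial scale in high contrast}, arXiv:2609.27647.

\bibitem{AKM} S. Armstrong, T. Kuusi, and J.-C. Mourrat, \emph{Quantitative stochastic homogenization and large-scale regularity}, Grundlehren Math. Wiss. 352, Springer, 2019.

\bibitem{AKS1} S. Armstrong, T. Kuusi, and C. Smart, \emph{Large-scale analyticity and unique continuation for periodic elliptic equations}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{AKS2} S. Armstrong, T. Kuusi, and C. Smart, \emph{Optimal unique continuation for periodic elliptic equations on large scales}, preprint (2021).

\bibitem{AS} S. Armstrong and C. Smart, \emph{Quantitative stochastic homogenization of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987).

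\bibitem{BG} P. Bella and A. Giunti, \emph{Green's function for elliptic systems: moment bounds}, Netw. Heterog. Media 13 (2018).

\bibitem{BGO} P. Bella, A. Giunti, and F. Otto, \emph{Effective multipoles in random media}, Comm. Partial Differential Equations 45 (2020).

\bibitem{BDH} A. Black, R. Drogin, and F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.

\bibitem{Bourgain} J. Bourgain, \emph{On a homogenization problem}, J. Stat. Phys. 172 (2018).

\bibitem{DLP} M. Duerinckx, M. Lemm, and F. Pagano, \emph{On Bourgain's approach to stochastic homogenization}, arXiv:2406.09909.

\bibitem{Elgart} A. Elgart, \emph{Lifshitz tails and localization in the three-dimensional Anderson model}, Duke Math. J. 146 (2009).

\bibitem{ESY} L. Erd\H{o}s, M. Salmhofer, and H.-T. Yau, \emph{Quantum diffusion of the random Schr\"odinger evolution in the scaling limit}, Acta Math. 200 (2008).

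\bibitem{Filonov} N. Filonov, \emph{Second-order elliptic equation of divergence form having a compactly supported solution}, J. Math. Sci. 106 (2001).

\bibitem{FO} J. Fischer and F. Otto, \emph{A higher-order large-scale regularity theory for random elliptic operators}, Comm. Partial Differential Equations 41 (2016).

\bibitem{GK} K. Gaw\k{e}dzki and A. Kupiainen, \emph{A rigorous block spin approach to massless lattice theories}, Comm. Math. Phys. 77 (1980).

\bibitem{GNO} A. Gloria, S. Neukamm, and F. Otto, \emph{A regularity theory for random elliptic operators}, Milan J. Math. 88 (2020).

\bibitem{GO} A. Gloria and F. Otto, \emph{The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations}, arXiv:1510.08290.

\bibitem{H} L. H\"ormander, \emph{Linear partial differential operators}, Springer, 1963.

\bibitem{KZZ} C. Kenig, J. Zhu, and J. Zhuge, \emph{Doubling inequalities and nodal sets in periodic elliptic homogenization}, Comm. Partial Differential Equations 47 (2022).

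\bibitem{Lehner} F. Lehner, \emph{Free cumulants and enumeration of connected partitions}, European J. Combin. 23 (2002).

\bibitem{LS} F. Lin and Z. Shen, \emph{Nodal sets and doubling conditions in elliptic homogenization}, Acta Math. Sin. (Engl. Ser.) 35 (2019).

\bibitem{LSW} W. Littman, G. Stampacchia, and H. F. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem{Miller} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974).

\bibitem{NW} C. St. J. A. Nash-Williams, \emph{Edge-disjoint spanning trees of finite graphs}, J. London Math. Soc. 36 (1961).

\bibitem{Plis} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. 11 (1963).

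\bibitem{SU} J. Sylvester and G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. 125 (1987).

\bibitem{Tutte} W. T. Tutte, \emph{On the problem of decomposing a graph into $n$ connected factors}, J. London Math. Soc. 36 (1961).

\bibitem{YYY} F. Yang, H.-T. Yau, and J. Yin, \emph{Delocalization and quantum diffusion of random band matrices in high dimensions I: self-energy renormalization}, preprint (2021).

\end{thebibliography}

\end{document}
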